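# A Sublinear-Time Spectral Clustering Oracle with Polylogarithmic Space

Claude

*Autonomous unpublished manuscript*

## Abstract

We study spectral clustering oracles for graphs that consist of $k$ clusters of comparable size, each with inner conductance at least $\varphi$ and outer conductance at most $\varepsilon$. For constant $k$, every previous oracle with space $S$ and query time $T$ has $S\cdot T\gtrsim n$, and this trade-off is known to be necessary for a basic clustering task when the algorithm sees only endpoints of freshly sampled random walks.

We show that the trade-off is not inherent. If $\varepsilon/\varphi^2$ is below a constant independent of $k$, our oracle answers a membership query in time $\widetilde O(\sqrt{nk}\cdot n^{O(\varepsilon/\varphi^2)}/\varphi^2)$ using $\operatorname{polylog} n$ bits of memory, random bits included. It needs no preprocessing and misclassifies an $O(\varepsilon/\varphi^2)$ fraction of the vertices. We also prove that every oracle satisfies $S\cdot T^2=\Omega(n)$, whatever its preprocessing time, so the exponent $1/2$ is optimal in small space. Our main tool is a high-precision estimator of collision probabilities that runs in birthday-paradox time without storing its samples.

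## 1 Introduction

The goal of graph clustering is to split the vertices of a graph into groups that are well connected inside and sparsely connected to each other. When the graph is very large, one would like to learn the group of a given vertex without computing the whole partition. A *spectral clustering oracle* does this. It stores a small data structure and answers $\mathrm{WhichCluster}(G,x)$ queries in sublinear time, consistently with one partition that is close to the ground truth.

Suppose for now that $k$ and $\varphi$ are constants. The first oracles [CPS15, Pen20] needed a logarithmic gap between inner and outer conductance. Gluch et al. [GKLMS21] removed this need, with query time and space $n^{1/2+O(\varepsilon)}$. Shen and Peng [SP23] made the preprocessing time polynomial in $k$, under a $\operatorname{poly}(k)$ gap. Kapralov, Kochetkova and Wrzos-Kaminska [KKW26] then obtained a query time that decreases with $k$.

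All these oracles store the endpoints of about $\sqrt n$ random walks and count collisions. Shen, Zhu, Peng and Huang [SZPH26] asked how much of this memory is needed. For $1\le M\le n^{1/2-O(\varepsilon)}$, they achieved space $\widetilde O(Mn^{O(\varepsilon)})$ and query time $\widetilde O(n^{1+O(\varepsilon)}/M)$. They also proved that distinguishing one cluster from two requires $S\cdot T=\Omega(n)$ if the graph is accessed only through endpoints of random walks. This suggested that an oracle with very little memory must take nearly linear time per query.

We show that the memory can be reduced to $\operatorname{polylog} n$ while the query time stays $n^{1/2+O(\varepsilon)}$. The following table omits logarithmic factors and takes $k,\varphi,\varepsilon$ to be constants.

| Oracle | Space | Query time |
|---|---|---|
| [GKLMS21], [SP23] | $n^{1/2+O(\varepsilon)}$ | $n^{1/2+O(\varepsilon)}$ |
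| [KKW26] | $n^{1/2+O(\varepsilon\log(1/\varepsilon))}$ | $n^{1/2+O(\varepsilon\log(1/\varepsilon))}$ |
| [SZPH26] | $M\cdot n^{O(\varepsilon)}$ | $n^{1+O(\varepsilon)}/M$ |
| **Theorem 1** | $\operatorname{polylog} n$ | $n^{1/2+O(\varepsilon)}$ |

### 1.1 Basic definitions

Let $G=(V,E)$ be a $d$-regular graph with $V=[n]$.

**Definition 1.1 (Conductance).** The *outer conductance* of $C\subseteq V$ is $\frac{|E(C,V\setminus C)|}{d|C|}$. Its *inner conductance* is the minimum of $\frac{|E(A,C\setminus A)|}{d|A|}$ over $A\subseteq C$ with $0<|A|\le|C|/2$, and is $1$ if $|C|=1$.

**Definition 1.2 (Clustering).** A *$(k,\varphi,\varepsilon)$-clustering* is a partition $C_1,\dots,C_k$ of $V$ into sets of inner conductance at least $\varphi$ and outer conductance at most $\varepsilon$, with $\gamma\frac nk\le|C_i|\le\frac{n}{\gamma k}$ for all $i$. Here $\gamma\in(0,1]$ is a fixed constant.

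Throughout we write
$$\delta=\varepsilon/\varphi^2,\qquad m=n/k .$$
Hidden constants depend only on $\gamma$, and $\widetilde O$ hides $\operatorname{polylog} n$ factors. We assume that $n$ exceeds a large constant, $d\le n$, $\varphi\ge1/n$, and that the parameters are known.

A *probe* returns the $i$-th neighbor of a vertex in constant time. The adjacency lists are read-only. *Space* counts the data structure, the working memory and all random bits.

### 1.2 Main results

**Theorem 1.** *There is a constant $c>0$ such that the following holds. Let $G$ admit a $(k,\varphi,\varepsilon)$-clustering $C_1,\dots,C_k$ with $0<\delta\le c$. There is an oracle whose data structure is a uniformly random string of $\operatorname{polylog} n$ bits. Given this string, it answers any $\mathrm{WhichCluster}$ query deterministically in*
$$\widetilde O\big(\sqrt{nk}\cdot n^{O(\delta)}/\varphi^2\big)\ \text{ time and }\ \operatorname{polylog} n\ \text{ space.}$$
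*The answer is a label or "outlier". With probability at least $1-1/n$, at most $k$ labels occur, and their classes can be numbered $U_1,\dots,U_k$ (some possibly empty) so that:*

1. $\sum_{i}|U_i\triangle C_i|=O(\delta)\,n$.
2. *For every $i$,* $|U_i\triangle C_i|=O(\delta)\cdot\min\{k,(k/\varepsilon)^{40\delta}\}\cdot|C_i|$.

The space bound does not depend on $k,d,\varphi$ or $\varepsilon$, and no random oracle or cryptographic assumption is used. Outliers count as errors. Remark 4.7 explains how to obtain labels in $[k]$.

Saving space costs no accuracy relative to the earlier oracles:

- Under the assumption $\varepsilon\ll\varphi^3/\log k$ of [GKLMS21], we have $(k/\varepsilon)^{40\delta}=O(1)$. The error per cluster is then $O(\varepsilon/\varphi^2)$, compared with their $O(\varepsilon\log k/\varphi^3)$.
- In the setting of [SP23], the error per cluster is $O(k\delta)$, compared with $O(k^{3/2}\delta^{1/3})$.
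- The overall error rate is $O(\delta)$, compared with $O(\delta^{1/3}\log^2(1/\delta))$ in [KKW26].

For growing $k$, the oracle of [KKW26] answers queries about $k$ times faster than ours, using about $\sqrt{nk}$ space.

Theorem 1 rests on the following result, which is not specific to graphs.

**Theorem 2 (Collision estimation).** *Let $F:\{0,1\}^w\to[n]$ and $\sigma:\{0,1\}^w\to\{\pm1\}$. For uniform $\omega\in\{0,1\}^w$, put*
$$\mu(v)=\Pr[F(\omega)=v],\qquad g(v)=\mathbb E\big[\sigma(\omega)\mathbf 1\{F(\omega)=v\}\big].$$
*Given $\xi\in(0,1)$ and $b\le1$ with $\|\mu\|^2\le b$, one can estimate $\|g\|^2$ within $\pm\xi b$ with probability at least $1-n^{-5}$. The algorithm evaluates $F$ and $\sigma$ at most $b^{-1/2}\operatorname{poly}(\xi^{-1}\log n)$ times. Its space, and its additional time per evaluation, are $\operatorname{poly}(w,\log(n/\xi))$.*

**Corollary 1.3.** *One can distinguish a $\varphi$-expander from a disjoint union of two $\varphi$-expanders of equal size in $\widetilde O(\sqrt n/\varphi^2)$ time and $\operatorname{polylog} n$ space.*

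Thus the bound $S\cdot T=\Omega(n)$ of [SZPH26] does not extend to the adjacency-list model. In their model every walk is freshly sampled. With adjacency lists, an algorithm can choose the coins of a walk and replay it.

Finally, no amount of preprocessing gives a small-space oracle with query exponent below $1/2$.

**Theorem 3 (Informal; see Appendix A).** *For $k=2$, constant $\varphi$ and any $\varepsilon\ge0$, every oracle that stores $S$ bits, makes $T$ probes per query and misclassifies at most $n/20$ vertices satisfies $(S+1)(T+1)^2=\Omega(n)$.*

### 1.3 Related work

Counting collisions of random walks goes back to the expansion tester of Goldreich and Ron [GR00]. It was extended to testing $k$-clusterability in [CPS15, CKKMP18]. The latter paper also shows that an $n^{\Omega(\varepsilon)}$ overhead is necessary for testing. Memory lower bounds for distribution testing from independent samples appear in [DGKR19]. Our oracle is a space-efficient local computation algorithm in the sense of [ARVX12].

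Finding a collision in small space by iterating a random function is due to Pollard [Pol75]. We use the variant in which trails stop at distinguished points [vOW99]. Beame, Clifford and Machmouchi [BCM13] applied cycle finding to element distinctness, assuming a random oracle. Chen, Jin, Williams and Wu [CJWW22] replaced the random oracle by a layered hash family, and Lyu and Zhu [LZ23] simplified and extended their analysis.

We use this hash family and its decomposition of a trail into levels. Those papers bound, up to constant factors, the probability of finding a given collision. We need a signed sum over all collisions of a non-uniform distribution, to polynomially small relative precision. We obtain it by a different analysis, based on moment recursions.

Approximating the spectral projection by a polynomial with small coefficients is an idea of [KKW26]. Classifying a vertex by comparing it directly with sampled vertices follows [CPS15, SP23]. Theorem 3 uses the multi-instance method for lower bounds with preprocessing (see [ACDW20]). A bound of the same form is known for discrete logarithms [CK18].

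## 2 Preliminaries

We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\mathbf 1_x,\mathbf 1_C$ for indicator vectors. Let $L=I-A_G/d$ be the normalized Laplacian, with eigenvalues $\lambda_1\le\dots\le\lambda_n$ and orthonormal eigenvectors $u_1,\dots,u_n$. Let $M=I-L/2$ be the lazy walk matrix.

The *spectral embedding* of $x$ is $f_x=(u_1(x),\dots,u_k(x))$. Let $P$ and $Q$ be the orthogonal projections onto $\operatorname{span}(u_1,\dots,u_k)$ and $\operatorname{span}(\mathbf 1_{C_1},\dots,\mathbf 1_{C_k})$, respectively. Then $\langle f_x,f_y\rangle=\langle P\mathbf 1_x,P\mathbf 1_y\rangle$.

Apply Cheeger's inequality to $G[C_i]$, made $d$-regular by loops. For any vectors $(v_x)_{x\in C_i}$ with mean $\bar v$, it gives
$$\frac1d\sum_{\{x,y\}\in E(G[C_i])}\|v_x-v_y\|^2\ \ge\ \frac{\varphi^2}{2}\sum_{x\in C_i}\|v_x-\bar v\|^2. \tag{1}$$
In particular $L\succeq\frac{\varphi^2}{2}(I-Q)$. The next lemma collects standard consequences (compare [GKLMS21]).

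**Lemma 2.1.** *If $\delta\le1/8$, then:*

1. $\lambda_k\le2\varepsilon$ *and* $\lambda_{k+1}\ge\varphi^2/2$.
2. $\|P-Q\|\le2\sqrt\delta$ *and* $\|P-Q\|_F^2\le8k\delta$.
3. $\|M^t\mathbf 1_x\|^2\le\frac1{\gamma m}+e^{-\varphi^2t/4}$ *for all $x$ and $t$.*
4. $\|f_x\|^2=O(n^{16\delta}/m)$ *for all $x$.*

*Proof.* For $v$ in the range of $Q$, only edges between clusters contribute to $v^TLv$. So $(a-b)^2\le2a^2+2b^2$ gives $v^TLv\le2\varepsilon\|v\|^2$. Together with (1), this proves item 1.

For $v$ in the range of $P$, we have $\frac{\varphi^2}2\|(I-Q)v\|^2\le v^TLv\le2\varepsilon\|v\|^2$. The same holds with $P$ and $Q$ exchanged. Hence $P(I-Q)$ and $(I-P)Q$ have norm at most $2\sqrt\delta$, and for every $v$,
$$\|(P-Q)v\|^2=\|P(I-Q)v\|^2+\|(I-P)Qv\|^2\le4\delta\big(\|(I-Q)v\|^2+\|Qv\|^2\big).$$
Since $P-Q$ has rank at most $2k$, item 2 follows.

Every distribution $\nu$ has $\|Q\nu\|^2=\sum_i\nu(C_i)^2/|C_i|\le\frac1{\gamma m}$. Since $M^2\preceq M$,
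$$\|M\nu\|^2\le\|\nu\|^2-\tfrac{\varphi^2}{4}\big(\|\nu\|^2-\tfrac1{\gamma m}\big).$$
Iterating gives item 3. For item 4, use $(1-\varepsilon)^t\|f_x\|\le\|M^t\mathbf 1_x\|$ with $t=\lceil4\ln n/\varphi^2\rceil$. ∎

We also use two published results.

**Lemma 2.2 (Nisan [Nis92]).** *For every constant $A$, there is a generator with seed length $O(\log^2n)$ with the following property. For every read-once branching program of width and length at most $n^A$, replacing its random bits by the generator's output changes the distribution of the final state by at most $n^{-A}$ in total variation. Each output bit is computable from the seed in $\operatorname{polylog} n$ time and space.*

**Lemma 2.3 (Bellare and Rompel [BR94]).** *Let $t\ge4$ be even, and let $X$ be a sum of $t$-wise independent variables in $[0,1]$. Then $\Pr[|X-\mathbb EX|\ge a]\le8\big((t\,\mathbb EX+t^2)/a^2\big)^{t/2}$.*

## 3 Spectral clustering oracle

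### 3.1 Our techniques

View the endpoint of a random walk as a function $F(\omega)$ of its coins $\omega$. We hash the endpoint to obtain the coins of the next walk, and repeat. This produces a *trail* of samples. Every walk starts afresh from a queried vertex, so a long trail does not drift out of the cluster.

Two trails that share a vertex stay together afterwards. We can therefore detect a collision among $N^2$ pairs of samples by comparing the ends of two trails of length about $N$. We locate the collision by replaying both trails.

There are two difficulties. First, a truly random hash function is too large to store. Second, for constant $\varepsilon$, a walk usually leaves its cluster before it mixes. Recovering the spectral embedding then requires a signed combination of walks with coefficients of size $n^{O(\delta)}$. Because of the resulting cancellation, the hash function may bias the collision statistics only by a factor $1\pm n^{-\Theta(\delta)}$.

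We add the levels of the hash function one at a time. Each level doubles the expected trail length and almost exactly quadruples the signed collision probability. The error at a level is governed by at most four trails, which query that level only $O(\log n)$ times. So $O(\log n)$-wise independence suffices. A stopping-time argument controls the accumulated error.

This gives dot products of spectral embeddings in small space. To cluster without storing a similarity graph, we generate landmark vertices from a short seed and name each cluster by its first landmark that passes a density test.

### 3.2 The collision estimator

Let $\Omega=\{0,1\}^w$, and note that $b\ge\|\mu\|^2\ge1/n$. For a large absolute constant $C_1$, set
$$H=\lceil\log_2n\rceil,\qquad R=C_1H^2/\xi,\qquad\theta=R^{-7},\qquad J=\max\{0,\lfloor\log_4(\theta/b)\rfloor\}.$$
Then $J\le H$ and $4^Jb\ge\theta/4$. If $J\ge1$, then also $4^Jb\le\theta$. Choose an integer $r=O(\log(n/\xi))$ such that $\zeta:=8\cdot2^{-r}\le\theta/n^2$.

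Let $h_1,\dots,h_J:[n]\to\Omega\cup\{\star\}$ be independent hash functions, each $4r$-wise independent. Each value is $\star$ with probability $1/2$ and is otherwise uniform in $\Omega$. Random polynomials over a binary field provide such functions, with description size and evaluation time $\operatorname{poly}(w,r,\log n)$.

**Definition 3.1 (Trail).** For $0\le\ell\le J$, the *$\ell$-trail* from $\omega$ is the following sequence of strings $\omega_0=\omega,\omega_1,\dots$, with vertices $v_i=F(\omega_i)$. If $h_j(v_i)=\star$ for all $j\le\ell$, the trail ends at $v_i$. Otherwise $\omega_{i+1}=h_j(v_i)$ for the least $j$ with $h_j(v_i)\ne\star$. Let $\operatorname{end}_\ell(\omega)$ be the last vertex, or $\bot$ if the trail is infinite.

The continuation of a trail depends only on its current vertex. So a finite trail has distinct vertices, and the common vertices of two finite $\ell$-trails form a suffix of both. In particular, two finite $\ell$-trails meet if and only if they have the same end.

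If $\operatorname{end}_\ell(\omega)=\operatorname{end}_\ell(\omega')\ne\bot$, let $v_i=v'_j$ be the first common vertex and define
$$\psi_\ell(\omega,\omega')=\sigma(\omega_i)\,\sigma(\omega'_j).$$
Otherwise define $\psi_\ell(\omega,\omega')=0$.

**Algorithm 1: Trial$(F,\sigma)$**

1. Draw $h_1,\dots,h_J$ and independent uniform $\omega,\omega'\in\Omega$.
2. Follow both $J$-trails for at most $N_{\max}=\lceil2^{J+6}/(\xi\theta)\rceil$ vertices, keeping only the current string and a counter. Return $0$ unless both end, and at the same vertex.
3. Restart both trails, and advance the longer one by the difference of their lengths.
4. Advance both together until their vertices agree. Return the product of the signs of the two current strings.

The estimator of Theorem 2 averages $O((\xi\theta)^{-2})$ pairwise independent trials. It returns $4^{-J}$ times the median of $O(\log n)$ independent such averages. In Section 4.2 we derive the following consequence.

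**Lemma 3.2 (Dot product oracle).** *Let $\delta\le c$ and $\eta\in[1/n,1]$. Given a random seed of $\operatorname{polylog} n$ bits, an estimate of $\langle f_x,f_y\rangle$ can be computed in $\sqrt m\cdot n^{O(\delta)}\operatorname{poly}(\eta^{-1}\log n)/\varphi^2$ time and $\operatorname{polylog} n$ space. With probability at least $1-2n^{-3}$ over the seed, the error is at most $\eta/m$ for all pairs $x,y$.*

### 3.3 The clustering oracle

Put
$$z_x=\sqrt m\,P\mathbf 1_x,\qquad\rho=\sqrt\gamma/100 .$$
Lemma 3.2 with $\eta=\rho^2/4$ gives estimates $D(x,y)$ of $\|z_x-z_y\|$ and $D(x)$ of $\|z_x\|$, each with error at most $\rho$.

Let $s=\lceil C_2k\log n\rceil$ for a large constant $C_2$. The *landmarks* $y_1,\dots,y_s$ are $t_0$-wise independent vertices, where $t_0=12\lceil\log_2n\rceil$. Each landmark equals any given vertex with probability $(1\pm0.1)/n$. They are values of a random polynomial over a field of size $\operatorname{poly}(n)$, reduced modulo $n$, and are recomputed when needed. We count landmarks with multiplicity.

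The data structure consists of this polynomial and the seed of Lemma 3.2.

**Algorithm 2: IsDense$(y)$**

1. Count the indices $j\in[s]$ with $D(y,y_j)\le3\rho$.
2. Accept if the count is at least $\frac{\gamma s}{4k}$ and $D(y)\ge\sqrt\gamma/2$.

**Algorithm 3: FirstDense$(x)$**

1. If more than $\frac{4s}{\gamma k}$ indices $j$ have $D(x,y_j)\le11\rho$, return *outlier*.
2. Among the indices $j$ with $D(x,y_j)\le11\rho$, return the least one for which IsDense$(y_j)$ accepts. If there is none, return *outlier*.

**Algorithm 4: WhichCluster$(G,x)$**

1. Let $j=$ FirstDense$(x)$.
2. If $j$ is *outlier*, return *outlier*. Otherwise return FirstDense$(y_j)$.

## 4 Analysis of the oracle

### 4.1 Proof of Theorem 2

Fix $h_1,\dots,h_\ell$. For independent uniform $\omega,\omega'$, let $\mu_\ell(v)=\Pr[\operatorname{end}_\ell(\omega)=v]$ for $v\in[n]$, and define
$$\alpha_\ell=\Pr[\operatorname{end}_\ell(\omega)=\bot],\quad\beta_\ell=\sum_v\mu_\ell(v)^2,\quad\kappa_\ell=\sum_v\mu_\ell(v)^4,\quad\Psi_\ell=\mathbb E\,\psi_\ell(\omega,\omega').$$
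Let $\Lambda_\ell$ be the expected number of vertices of the $\ell$-trail from $\omega$, where an infinite trail counts as $0$. All these quantities are functions of $h_1,\dots,h_\ell$. Initially
$$\alpha_0=0,\qquad\beta_0\le b,\qquad\kappa_0\le b^2,\qquad\Psi_0=\|g\|^2,\qquad\Lambda_0=1.$$

The first lemma describes the effect of one more level.

**Lemma 4.1.** *Let $\ell<J$, and let $\mathbb E'$ denote expectation over $h_{\ell+1}$ with $h_1,\dots,h_\ell$ fixed. For an absolute constant $C$:*

1. $\mathbb E'\beta_{\ell+1}\le4\beta_\ell+\zeta$.
2. $\mathbb E'\alpha_{\ell+1}\le2\alpha_\ell+2\beta_\ell+\zeta$.
3. $\mathbb E'\kappa_{\ell+1}\le16\kappa_\ell+C\beta_\ell^{5/2}+\zeta$.
4. $\mathbb E'\beta_{\ell+1}^2\le16\beta_\ell^2+16\kappa_\ell+C\beta_\ell^{5/2}+\zeta$.
5. $|\mathbb E'\Psi_{\ell+1}-4\Psi_\ell|\le C\beta_\ell(\alpha_\ell+\sqrt{\beta_\ell})+\zeta$.
6. $\mathbb E'\Lambda_{\ell+1}\le2\Lambda_\ell+n\zeta$.

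*Proof.* Call an $\ell$-trail a *block* and an $(\ell+1)$-trail a *run*. A run is a concatenation of blocks. When a block ends at $u$, the run stops if $h_{\ell+1}(u)=\star$, and otherwise continues with the block from $h_{\ell+1}(u)$. Each item concerns at most four runs from independent uniform strings.

We first prove the bounds, without the terms involving $\zeta$, for a fully random $h_{\ell+1}$.

**A coupling.** Give each run an independent *list* of independent uniform strings. The length $N$ of a list satisfies $\Pr[N=j]=2^{-j}$ for $j\ge1$. Thus $\mathbb EN=2$, $\mathbb E\binom N2=2$, and all moments of $N$ are finite.

Generate the runs in order, each starting at the first entry of its list, and define $h_{\ell+1}$ as it is needed. Suppose the current block ends at $u$.

- If $h_{\ell+1}(u)$ is undefined, set it to the next entry of the list, or to $\star$ if there is none.
- If it is already defined, we say the run *leaves its list* at $u$. From then on it retraces earlier blocks and needs no new values.

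This produces the correct distribution, because $N$ is memoryless.

A *match* is a pair of distinct list positions whose blocks are finite and have the same end. If a run leaves its list at a vertex that it defined itself, it is infinite. If it leaves at a vertex defined by an earlier run, then there is a match between the two lists, and the two runs have the same value of $\operatorname{end}_{\ell+1}$.

Two given positions match with probability $\beta_\ell$. Three given positions all match with probability $\sum_v\mu_\ell(v)^3\le\beta_\ell^{3/2}$.

**Items 1, 2 and 6.** If runs 1 and 2 end at the same vertex, then run 2 leaves its list at a vertex defined by run 1. The expected number of matches between their lists is $4\beta_\ell$, which gives item 1.

If run 1 is infinite, its list contains an infinite block or a match. The expected numbers of these are $2\alpha_\ell$ and $2\beta_\ell$, which gives item 2. If run 1 is finite, it is the concatenation of the blocks of its list, which gives item 6.

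**Item 3.** Suppose four runs end at the same vertex. Each of runs 2, 3 and 4 leaves its list at a vertex defined by an earlier run. This gives three matches that form a spanning tree on the four lists. As edges between positions, they form a forest with component sizes $(4)$, $(3,2)$ or $(2,2,2)$.

In the first case there is one position in each list, and the expected number of such quadruples is $16\kappa_\ell$. The expected numbers of the other two configurations are $O(\beta_\ell^{5/2})$ and $O(\beta_\ell^3)$.

**Item 4.** The left side is the probability that runs 1 and 2 end at a common vertex and runs 3 and 4 end at a common vertex. Item 3 covers the case where these two vertices coincide.

Otherwise, run 2 leaves its list at a vertex defined by run 1, and run 4 leaves its list at a vertex defined by run 3. So there is a match between lists 1 and 2 and a match between lists 3 and 4. These two events are independent, and each has probability at most $4\beta_\ell$.

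**Item 5.** Let $Y$ be the sum of $\psi_\ell$ over all pairs consisting of an entry of list 1 and an entry of list 2. Then $\mathbb EY=4\Psi_\ell$. Let $X$ count the matches between the two lists, so $|Y|\le X$. Let $X'\ge X$ count all matches within or between the two lists, plus all infinite blocks in them. Write $\psi$ for the value of $\psi_{\ell+1}$ on the two runs.

- If $X=0$, then $\psi=Y=0$.
- If $X=X'=1$, then run 1 traverses its whole list, and run 2 follows its own list up to the matched block. The earlier blocks of run 2 are disjoint from run 1, since their ends differ from the ends of its blocks. The matched block meets only its partner. So the runs first meet where these two blocks first meet, and $\psi=Y$.
- Otherwise $X\ge1$ and $X'\ge2$, so $|\psi-Y|\le X+1\le2X(X'-1)$.

The product $X(X'-1)$ counts pairs consisting of a match between the lists and either an infinite block, a disjoint match, or a match sharing one position with it. Its expectation is $O(\alpha_\ell\beta_\ell+\beta_\ell^2+\beta_\ell^{3/2})$. This gives item 5.

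**Limited independence.** For fixed starting strings, the runs are determined by a decision tree that queries $h_{\ell+1}$ at distinct vertices. Each leaf of depth at most $4r$ has the same probability for a $4r$-wise independent function as for a fully random one. In the fully random case, the depth exceeds $4r$ only if some list is longer than $r$. This has probability at most $4\cdot2^{-r}$.

So the expectation of any function of the runs with values in $[-1,1]$ changes by at most $\zeta$. Finite trails have at most $n$ vertices, which accounts for the term $n\zeta$ in item 6. ∎

Next we show that the errors remain small over all levels.

**Lemma 4.2.** *We have $\big|4^{-J}\,\mathbb E\Psi_J-\|g\|^2\big|\le\xi b/4$ and $\mathbb E\Lambda_J\le2^{J+1}$.*

*Proof.* The second claim follows from item 6 of Lemma 4.1 and $n\zeta\le1$. The first is trivial for $J=0$, so assume $J\ge1$ and hence $4^Jb\le\theta$. Normalize by setting
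$$B_\ell=\frac{\beta_\ell}{4^\ell b},\qquad K_\ell=\frac{\kappa_\ell}{16^\ell b^2},\qquad Z_\ell=\frac{\Psi_\ell}{4^\ell b}.$$
Note that $\zeta/b^2\le\theta$. Item 1 gives $\mathbb E'B_{\ell+1}\le B_\ell+\theta$, so $\mathbb EB_\ell\le2$. Item 2 then gives $\mathbb E\alpha_{\ell+1}\le2\mathbb E\alpha_\ell+5\cdot4^\ell b$, so $\mathbb E\alpha_\ell\le\frac52\,4^\ell b$. Consequently
$$\mathbb E\big[\alpha_\ell+\sqrt{\beta_\ell}\big]\le5\sqrt\theta. \tag{2}$$

Let $\tau$ be the first level with $B_\tau>R$, or $\infty$ if there is none. On the event $\tau>\ell$, we have $B_\ell^2\sqrt{\beta_\ell}\le R^{5/2}\sqrt\theta=1/R$. For large $C_1$, items 3 and 4 therefore give, on this event,
$$\mathbb E'K_{\ell+1}\le K_\ell+\tfrac1H,\qquad\mathbb E'B_{\ell+1}^2\le B_\ell^2+K_\ell+\tfrac1H .$$
Summing the increments of the stopped processes yields first $\mathbb EK_{\min(\ell,\tau)}\le2$ and then $\mathbb EB_{\min(\ell,\tau)}^2\le4H$, for all $\ell\le J$. Applying item 1 from level $\tau$ onwards, and using $B_\tau>R$, we get
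$$\mathbb E\big[B_\ell\mathbf 1\{\tau\le\ell\}\big]\le\mathbb E\big[B_\tau\mathbf 1\{\tau\le\ell\}\big]+H\theta\le\frac{4H}R+H\theta\le\frac{5H}R. \tag{3}$$

We always have $\alpha_\ell+\sqrt{\beta_\ell}\le2$. Split according to whether $\tau>\ell$. Then item 5, (2) and (3) give
$$|\mathbb EZ_{\ell+1}-\mathbb EZ_\ell|\le C\,\mathbb E\big[B_\ell(\alpha_\ell+\sqrt{\beta_\ell})\big]+\theta\le C\Big(5R\sqrt\theta+\frac{10H}R\Big)+\theta=O\Big(\frac HR\Big).$$
Hence $|\mathbb EZ_J-Z_0|=O(H^2/R)\le\xi/4$ for large $C_1$. Finally, $Z_0=\|g\|^2/b$. ∎

*Proof of Theorem 2.* A trial returns $\psi_J(\omega,\omega')$ unless one of its trails is finite and has more than $N_{\max}$ vertices. By Markov's inequality, this has probability at most $2\cdot2^{J+1}/N_{\max}\le\xi\theta/16$.

Divide the output of a trial by $4^Jb\ge\theta/4$. The result has absolute value at most $4/\theta$. By Lemma 4.2, its mean is within $\xi/2$ of $\|g\|^2/b$. By Chebyshev's inequality, an average of $O((\xi\theta)^{-2})$ pairwise independent copies is within $\xi/2$ of this mean with probability at least $3/4$. Taking the median reduces the failure probability to $n^{-5}$.

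A trial makes $O(N_{\max})$ evaluations, and $2^J\le b^{-1/2}$. It stores the hash functions, $O(1)$ strings and $O(1)$ counters. To obtain pairwise independence, let the random bits of trial $i$ be $a+ia'$, for uniform $a,a'$ in a sufficiently large binary field. All of this takes $\operatorname{poly}(w,\log(n/\xi))$ bits. ∎

### 4.2 The dot product oracle

*Proof of Lemma 3.2.* Let $\eta'=c_1\eta\,n^{-16\delta}$ for a small constant $c_1$, and put
$$t=\Big\lfloor\min\Big\{\frac1{100\varepsilon},\frac{64\ln n}{\varphi^2}\Big\}\Big\rfloor,\qquad q=\big\lceil6400\,\delta\ln n+\ln(1/\eta')\big\rceil .$$
Then $\varphi^2t\ge\min\{\frac1{200\delta},32\ln n\}\ge8\ln4$ and $\varphi^2tq\ge32\ln n$. Define
$$p(u)=\sum_{j=q}^{2q}\binom{2q}{j}u^j(1-u)^{2q-j}=\sum_{j=q}^{2q}p_ju^j .$$
On $[0,1]$ we have $0\le p(u)\le(4u)^q$ and $0\le1-p(u)\le(4(1-u))^q$. Moreover,
$$1\le W:=\sum_j|p_j|\le9^q=n^{O(\delta)}\operatorname{poly}(1/\eta).$$

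The top $k$ eigenvalues of $M^t$ are at least $0.99$, so $p$ maps them into $[1-\eta',1]$. The others are at most $e^{-\varphi^2t/4}$, so $p$ maps them to at most $e^{-\varphi^2tq/8}\le n^{-4}$. For $v=\mathbf 1_x\pm\mathbf 1_y$, item 4 of Lemma 2.1 gives
$$\big|\,\|p(M^t)v\|^2-\|Pv\|^2\big|\le2\eta'\|Pv\|^2+4n^{-8}\le\frac{\eta}{2m}.$$

Consider the following sampler. Choose $j$ with probability $|p_j|/W$, choose one of the two terms of $v$ uniformly, and take $jt$ lazy steps from the corresponding vertex. Output the endpoint, with sign equal to the sign of $p_j$ times the sign of the chosen term.

Its signed vector is $p(M^t)v/(2W)$. Every walk has at least $qt$ steps. So by item 3 of Lemma 2.1 and convexity, the endpoint distribution has squared norm at most $2/(\gamma m)$.

After rounding its probabilities, this sampler is a read-once branching program of width and length $\operatorname{poly}(n)$. By Lemma 2.2, it can be implemented as a pair $(F,\sigma)$ on $w=O(\log^2n)$ bits, with total variation error $n^{-A}$ for any desired constant $A$. Since $W\le\operatorname{poly}(n)$, a large $A$ ensures that $4W^2\|g\|^2$ is within $\eta/(4m)$ of $\|p(M^t)v\|^2$. One evaluation takes $\widetilde O(1/\varphi^2)$ time and $\operatorname{polylog} n$ space.

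Apply Theorem 2 with $b=\min\{1,\frac3{\gamma m}\}$ and $\xi=\frac{\gamma\eta}{48W^2}$, and multiply the result by $4W^2$. This estimates $\|Pv\|^2$ within $\eta/m$. Finally,
$$\langle f_x,f_y\rangle=\tfrac14\big(\|P(\mathbf 1_x+\mathbf 1_y)\|^2-\|P(\mathbf 1_x-\mathbf 1_y)\|^2\big).$$
Use the same seed for all $2n^2$ choices of $v$, and take a union bound. ∎

*Proof of Corollary 1.3.* Let $t=\lceil8\ln n/\varphi^2\rceil$ and fix any vertex $x$. By item 3 of Lemma 2.1, $\|M^t\mathbf 1_x\|^2$ is at most $\frac1n+\frac1{n^2}$ for one expander, and lies in $[\frac2n,\frac2n+\frac1{n^2}]$ for two. Apply Lemma 2.2 and Theorem 2 with $\sigma\equiv1$, $b=3/n$ and $\xi=1/10$. ∎

### 4.3 Key properties of the embedding

Define the *centers* $a_i=\sqrt m\,\mathbf 1_{C_i}/|C_i|$. They are orthogonal and satisfy $\gamma\le\|a_i\|^2\le1/\gamma$. So distinct centers are more than $140\rho$ apart.

**Definition 4.3 (Good and bad vertices).** A vertex $x\in C_i$ is *good* if $\|z_x-a_i\|\le\rho$, and *bad* otherwise. Let $\mathrm{Bad}_i$ be the set of bad vertices in $C_i$. Let $N_i=\{x\in V:\|z_x-a_i\|\le17\rho\}$.

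For $x\in C_i$ we have $z_x-a_i=\sqrt m(P-Q)\mathbf 1_x$. Hence
$$\sum_i|\mathrm{Bad}_i|\le\frac{m\|P-Q\|_F^2}{\rho^2}=O(\delta n). \tag{4}$$

The next lemma shows that few vertices lie near a wrong center, and that a dense region away from the origin must be near a center.

**Lemma 4.4.** *Let $\delta\le c$.*

1. *For every $i$, $|N_i\setminus C_i|\le16\delta|C_i|$.*
2. *Suppose $\|z_y\|\ge\sqrt\gamma/3$ and the set $A=\{x:\|z_x-z_y\|\le4\rho\}$ has at least $\gamma m/8$ vertices. Then $\|z_y-a_i\|\le5\rho$ for some $i$.*

*Proof.* We have $\langle z_x,a_i\rangle=\|a_i\|^2(P\mathbf 1_{C_i})(x)$. Since $17\rho\le\|a_i\|/2$, every $x\in N_i$ has $(P\mathbf 1_{C_i})(x)\ge1/2$. Item 1 follows from $\|P\mathbf 1_{C_i}-\mathbf 1_{C_i}\|^2\le4\delta|C_i|$.

For item 2, let $\nu$ be the uniform distribution on a nonempty set $A'\subseteq A$. The vector $\sqrt mP\nu$ is the average of $z_x$ over $A'$. So item 2 of Lemma 2.1 gives
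$$\|z_y-\sqrt m\,Q\nu\|\le4\rho+2\sqrt{\delta m/|A'|}. \tag{5}$$
For small $c$, the right side is at most $5\rho$ whenever $|A'|\ge\gamma^3m/128$. Taking $A'=A$ gives
$$\frac\gamma{16}\le\|\sqrt m\,Q\nu\|^2=\sum_i\nu(C_i)^2\|a_i\|^2\le\frac{\max_i\nu(C_i)}\gamma .$$
So $|A\cap C_i|\ge\gamma^3m/128$ for some $i$. Now apply (5) to $A'=A\cap C_i$, for which $\sqrt m\,Q\nu=a_i$. ∎

To bound the error in each cluster separately, we need a moment bound. Its proof is a vector-valued form of the classical Stroock–Varopoulos argument.

**Lemma 4.5.** *Let $r=1/(40\delta)\ge1$. Then $\sum_x\|f_x\|^{2r}\le2n\big(\frac4{\gamma m}\big)^r$.*

*Proof.* With $\Sigma=\operatorname{diag}(\lambda_1,\dots,\lambda_k)\preceq2\varepsilon I$, the eigenvector equations read
$$\frac1d\sum_{y\sim x}(f_x-f_y)=\Sigma f_x. \tag{6}$$
Put $v_x=\|f_x\|^{r-1}f_x$ and $\Phi=\sum_x\|v_x\|^2$. We claim that for all $x,y$,
$$\|v_x-v_y\|^2\le r\,\big\langle f_x-f_y,\ \|f_x\|^{2r-2}f_x-\|f_y\|^{2r-2}f_y\big\rangle. \tag{7}$$
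Write $a=\|f_x\|$, $b=\|f_y\|$ and $\langle f_x,f_y\rangle=ab(1-\chi)$ with $\chi\ge0$. The left side of (7) is $(a^r-b^r)^2+2\chi a^rb^r$. The inner product on the right is
$$(a-b)(a^{2r-1}-b^{2r-1})+\chi ab(a^{2r-2}+b^{2r-2}).$$
The first terms are compared by Cauchy–Schwarz applied to $\int_b^aru^{r-1}du$, and the second terms by AM–GM. This proves (7).

Take the inner product of (6) with $\|f_x\|^{2r-2}f_x$ and sum over $x$. By (7), we get $\frac1d\sum_{\{x,y\}\in E}\|v_x-v_y\|^2\le2\varepsilon r\Phi$.

Let $\bar v_i$ and $\bar f_i$ be the means of $v_x$ and $f_x$ over $C_i$, and let $\Delta_i=\sum_{x\in C_i}\|v_x-\bar v_i\|^2$. Then (1) gives $\sum_i\Delta_i\le4\delta r\Phi=\Phi/10$. Next we show that
$$|C_i|\,\|\bar v_i\|^2\le4\Delta_i+|C_i|\,(2\|\bar f_i\|)^{2r}. \tag{8}$$
This inequality is homogeneous in $f$ and trivial if $\bar v_i=0$, so scale to $\|\bar v_i\|=1$. The number $\|v_x\|^{1/r}$ lies between $1$ and $\|v_x\|$. Therefore
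$$\|f_x-v_x\|\le\big|1-\|v_x\|\big|\le\|v_x-\bar v_i\|.$$
Averaging gives $\|\bar f_i-\bar v_i\|\le\sqrt{\Delta_i/|C_i|}$. So either $4\Delta_i\ge|C_i|$ or $\|\bar f_i\|\ge1/2$, which proves (8).

Finally, $\|\bar f_i\|^2=\|P\mathbf 1_{C_i}\|^2/|C_i|^2\le1/|C_i|$. Hence
$$\Phi=\sum_i\big(\Delta_i+|C_i|\,\|\bar v_i\|^2\big)\le\frac\Phi2+n\Big(\frac4{\gamma m}\Big)^r. \qquad∎$$

**Lemma 4.6.** *If $\delta\le c$, then $|\mathrm{Bad}_i|=O(\delta)\,(k/\varepsilon)^{40\delta}\,|C_i|$ for every $i$.*

*Proof.* Let $V_i=\sum_{x\in C_i}\|f_x-\bar f_i\|^2$, so that $\sum_{x\in C_i}\|f_x\|^2\le V_i+1$. For $y\notin C_i$, let $w_y\in[0,1]$ be the fraction of the edges at $y$ that go to $C_i$. Then $\sum_yw_y\le\varepsilon|C_i|$.

Take the inner product of (6) with $f_x$ and sum over $x\in C_i$. Use (1) on the internal edges, and $\langle f_y-f_x,f_x\rangle\le\|f_y\|^2/4$ on the boundary edges. This gives
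$$\frac{\varphi^2}2V_i\le2\varepsilon(V_i+1)+\frac14\sum_{y\notin C_i}w_y\|f_y\|^2 .$$
By Hölder's inequality and Lemma 4.5, the last sum is at most
$$(\varepsilon|C_i|)^{1-1/r}(2n)^{1/r}\frac4{\gamma m}=O(\varepsilon)\,(k/\varepsilon)^{40\delta}.$$
So $V_i=O(\delta)(k/\varepsilon)^{40\delta}$. Splitting off the mean of $z_x$ over $C_i$, we conclude that
$$\rho^2|\mathrm{Bad}_i|\le\sum_{x\in C_i}\|z_x-a_i\|^2=mV_i+\frac{m\|P\mathbf 1_{C_i}-\mathbf 1_{C_i}\|^2}{|C_i|}\le m(V_i+4\delta).\qquad∎$$

### 4.4 Proof of Theorem 1

Call a cluster *healthy* if at least half of its vertices are good. For large $C_2$, the following hold together with probability at least $1-n^{-2}$:

- **(a)** For every $y$, if $\{x:\|z_x-z_y\|\le4\rho\}$ has fewer than $\gamma m/8$ vertices, then it contains fewer than $\frac{\gamma s}{4k}$ landmarks.
- **(b)** Every healthy cluster contains at least $\frac{\gamma s}{4k}$ good landmarks.
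- **(c)** Every $N_i$ contains at most $\frac{4s}{\gamma k}$ landmarks.

Indeed, $|N_i|\le2m/\gamma$ by Lemma 4.4. So each of these at most $3n$ conditions concerns a count with mean $O(s/k)$, and fails only under a deviation of $\Omega(s/k)$. By Lemma 2.3, each fails with probability at most $n^{-4}$.

Assume (a)–(c) and the accuracy guarantee of Lemma 3.2. Together they hold with probability at least $1-1/n$.

**Dense landmarks.** Call a landmark *dense* if IsDense accepts it. By (a) and Lemma 4.4, a dense landmark lies within $5\rho$ of a center $a_i$. This center is unique, and we say that the landmark *belongs to $i$*. Let $j_i$ be the least index of a dense landmark belonging to $i$, if there is one.

Two good vertices $x,y$ of one cluster have $D(x,y)\le3\rho$ and $D(y)\ge\sqrt\gamma-2\rho$. So by (b), every good landmark of a healthy cluster $C_i$ is dense, and $j_i$ exists.

**Answers.** Suppose that $j_i$ exists and $\|z_x-a_i\|\le5\rho$. Every landmark with $D(x,y_j)\le11\rho$ lies in $N_i$. So by (c), step 1 of FirstDense$(x)$ does not reject. These landmarks include every dense landmark belonging to $i$, and none belonging to another center. Hence FirstDense$(x)=j_i$.

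Conversely, let $x$ be any vertex for which FirstDense$(x)$ returns an index $j$, and let $y_j$ belong to $i$. Then $x\in N_i$. By the previous paragraph applied to $y_j$, WhichCluster returns $j_i$.

Thus at most $k$ labels occur. Let $U_i$ be the set of vertices with label $j_i$, or the empty set if $j_i$ does not exist. Then $U_i\subseteq N_i$. If $C_i$ is healthy, $U_i$ contains all its good vertices. If it is not, then $|C_i|\le2|\mathrm{Bad}_i|$. In both cases Lemma 4.4 gives
$$|U_i\triangle C_i|\le16\delta|C_i|+2|\mathrm{Bad}_i| .$$
Item 1 of the theorem follows from (4). Item 2 follows from (4) and Lemma 4.6.

**Running time.** A call to FirstDense runs IsDense at most $\frac{4s}{\gamma k}=O(\log n)$ times. So a query uses $O(s\log n)=\widetilde O(k)$ dot products. Each takes $\widetilde O(\sqrt{n/k}\cdot n^{O(\delta)}/\varphi^2)$ time.

**Space.** Besides the two seeds, a query stores $O(1)$ counters and vertices, and the workspace of one dot product. This is $\operatorname{polylog} n$ bits. ∎

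**Remark 4.7 (Labels in $[k]$).** A label $j$ is in use exactly when WhichCluster$(G,y_j)=j$. So a label can be replaced by its rank among the labels in use. This costs either a factor $\widetilde O(k)$ in query time, still in $\operatorname{polylog} n$ space, or a precomputed table of $O(k\log n)$ bits. Giving the outliers arbitrary labels at most doubles the total error. For constant $k$, we thus obtain a full $k$-partition with error $O(\delta)|C_i|$ in each cluster, within the bounds of Theorem 1.

## 5 Conclusion

We have given a spectral clustering oracle that uses polylogarithmic space and no preprocessing, and answers queries in $n^{1/2+O(\varepsilon)}$ time for constant $k$ and $\varphi$. The exponent $1/2$ is optimal among oracles with $n^{o(1)}$ space. We have not optimized the powers of $\log n$ or the constant in $n^{O(\delta)}$, and both are large.

For constant $\varepsilon$ and polynomial space $S$, the best query time lies between $\sqrt{n/S}$ and roughly $\min\{\sqrt n,\,n/S\}\cdot n^{O(\varepsilon)}$, where the second upper bound is from [GKLMS21]. Closing this gap remains open, as does the optimal dependence on $k$ in small space.

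## Appendix A: Formal statement of Theorem 3 and proof

**Theorem 3 (Formal).** *There are constants $\varphi_0,c_0>0$ such that the following holds for all large $n$ divisible by $4$. Consider an oracle that reads all of $G$, stores $S$ bits, and then answers each query with one of two labels, using these bits and at most $T$ probes. Computation, working memory and shared randomness are unlimited.*

*Suppose that on every $3$-regular graph consisting of two disjoint $\varphi_0$-expanders with $n/2$ vertices each, it misclassifies at most $n/20$ vertices with probability at least $2/3$. Then $(S+1)(T+1)^2\ge c_0n$.*

*Proof.* Let $N=n/2$. Let $G_0$ be the union of three independent uniform perfect matchings on $[N]$, and let $\chi\in\{\pm1\}^N$ be uniform and independent of $G_0$.

Define $G$ on $[N]\times\{\pm1\}$ as follows. The $i$-th neighbor of $(v,e)$ is $(v',e\chi_v\chi_{v'})$, where $v'$ is the partner of $v$ in matching $i$. Then $G$ consists of two copies of $G_0$, distinguished by the value of $e\chi_v$.

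The graph $G_0$ is simple with probability bounded away from $0$ [Wor99], and has constant conductance with probability $1-o(1)$ [Fri08]. So $G$ is a valid input with probability $\Omega(1)$. Fix the oracle's randomness, and store one more bit to identify its two labels with $\pm1$. We obtain a deterministic oracle that, with probability at least some constant $p_0>0$, answers $\chi_v$ on $(v,1)$ for at least $0.9N$ values of $v$.

Draw $v_1,\dots,v_u$ independently and uniformly from $[N]$. Then
$$\Pr\big[\text{some string of }S+1\text{ bits makes all }u\text{ answers correct}\big]\ge p_0\cdot0.9^u. \tag{9}$$

Now fix a string, and run the $u$ queries in order, stopping each after $T$ probes. A *step* is either the draw of some $v_i$ or a probe of an edge of $G_0$ that has not yet been revealed. There are at most $Z=u(T+1)$ steps, and they involve at most $2Z$ vertices of $G_0$. Call a step a *collision* if the vertex that it produces has appeared before, and let $Y$ be the number of collisions.

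Suppose $Z\le N/4$. Given the past, a step is a collision with probability at most $2Z/(N-2Z)\le4Z/N$. Therefore $\mathbb E\,2^Y\le e^{4Z^2/N}$.

The vertices $v_1,\dots,v_u$ occupy at least $u-Y$ components of the revealed subgraph of $G_0$. The probes reveal only products $\chi_v\chi_{v'}$ along edges. So given the transcript, each component has an independent uniform global sign, while the answers are determined. All answers are thus correct with probability at most $\mathbb E\,2^{Y-u}$. A union bound over the strings, together with (9), gives
$$p_0\cdot0.9^u\le2^{S+1-u}\,e^{4Z^2/N}.$$

Choose $u=\Theta(S+1)$ so that $2^{S+1}/p_0\le1.2^u$. Then $u\ln1.5\le4u^2(T+1)^2/N$, which proves the theorem. If instead $Z>N/4$ for this $u$, the conclusion is immediate. ∎
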